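\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IT}{\mathbb{T}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\eins}{\mathbf{1}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\cstar}{$\mathrm{C}^*$}
\newcommand{\cc}{\simeq_{\mathrm{cc}}}
\newcommand{\scc}{\simeq_{\mathrm{scc}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{nota}[theorem]{Notation}
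\newtheorem{rem}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\title{Strongly self-absorbing \cstar-dynamical systems without amenability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Kirchberg's $\CO_\infty$-absorption theorem to all actions of all countable groups. Every such action on a Kirchberg algebra absorbs a can\-on\-i\-cal quasi-free action on $\CO_\infty$, and there is a unique outer action absorbed by all outer actions. This rests on a theorem for arbitrary second-countable, locally compact groups: the quasi-free actions on $\CO_\infty$ coming from a large class of unitary representations, including all those of infinite multiplicity, are semi-strongly self-absorbing, and they are classified up to cocycle conjugacy by weak equivalence of Fock representations. These actions need not be amenable or equivariantly Jiang--Su stable. It follows that a countable group is amenable if and only if all its semi-strongly self-absorbing actions are equivariantly Jiang--Su stable. The proofs are explicit and use no $K$-theory. They also yield an isomorphism theorem for Toeplitz--Pimsner algebras over arbitrary separable, unital coefficient algebras.
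\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\noindent
This paper is concerned with the (semi-)strongly self-absorbing actions introduced by Szab\'o in \cite{Sz1,Sz2}. Their purpose is to play the role in \cstar-dynamics that the strongly self-absorbing \cstar-algebras of Toms--Winter \cite{TW} play in the Elliott program. Two theorems account for much of that role. Kirchberg showed that every Kirchberg algebra absorbs $\CO_\infty$; see \cite{KP}. Winter \cite{Wi} showed that every strongly self-absorbing \cstar-algebra absorbs the Jiang--Su algebra $\CZ$.

Both theorems have dynamical versions in the presence of amenability. Absorption of actions on $\CO_\infty$ was proved for finite groups by Goldstein--Izumi \cite{GI}, for $\mathbb{Z}^N$ by Izumi--Matui \cite{IM}, for countable amenable groups by Szab\'o \cite{Sz3}, and for amenable actions by Suzuki \cite{Su}. These results culminated in the dynamical Kirchberg--Phillips theorem of Gabe--Szab\'o \cite{GS}. For equivariant $\CZ$-stability, the reader is referred to \cite{Sz4} and the recent preprints \cite{OAI,Ga}. Without amenability, the trivial actions on $\CO_\infty$ and $\CZ$ are not absorbed in general (cf.\ \cite{GL}), and the classification theory of \cite{GS} does not apply.

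We will show that there is nevertheless an absorption theorem for every countable group $G$. Each unitary representation $\rho$ of $G$ on a separable, infinite-dimensional Hilbert space induces a quasi-free action $\gamma^\rho$ on $\CO_\infty$. Let $\gamma^G$ be the one induced by the infinite multiple of the regular representation. \emph{An action of $G$ on a Kirchberg algebra is pointwise outer if and only if it absorbs $\gamma^G$.} More generally, an arbitrary action on a Kirchberg algebra absorbs $\gamma^{G/N}$, where $N$ is the subgroup acting by inner automorphisms; see Theorem \ref{absorption}. Thus $\gamma^G$ is the tensor unit among outer actions on Kirchberg algebras.

Behind this is a structure theory for quasi-free actions that holds for every second-countable, locally compact group. It applies to a class of representations that we call ample, which includes all representations of infinite multiplicity. \emph{For ample $\rho$, the action $\gamma^\rho$ is semi-strongly self-absorbing. For ample $\rho$ and $\tau$, the actions $\gamma^\rho$ and $\gamma^\tau$ are cocycle conjugate if and only if $\bigoplus_{n\geq1}\rho^{\otimes n}$ and $\bigoplus_{n\geq1}\tau^{\otimes n}$ are weakly equivalent}; see Theorems \ref{ssa} and \ref{classification}. All these actions are $KK^G$-equivalent to $\IC$ by \cite{Pi}, so the invariant is invisible to Kasparov theory. The closest earlier results are the uniqueness of faithful quasi-free actions of finite groups \cite{GI} and of countable amenable groups \cite{GS}, the latter confirming a conjecture of Izumi. We recover both in Corollary \ref{tempered}. For abelian groups, the invariant is a closed subsemigroup of the dual group. This semigroup is known to govern the ideals of the crossed product \cite{Kat} and the Rokhlin property for quasi-free flows \cite{BKR}.

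The last section of \cite{Sz2} discusses to what extent Winter's theorem holds equivariantly, and gives a counterexample for the circle group. We show that $\gamma^\rho$ is equivariantly $\CZ$-stable exactly when $\bigoplus_{n\geq1}\rho^{\otimes n}$ has almost invariant vectors. This gives a counterexample for every non-amenable group, and settles the matter for discrete groups: \emph{the equivariant version of Winter's theorem holds for a countable group if and only if the group is amenable}; see Corollary \ref{winter}.

The standard proof that $\CO_\infty$ is strongly self-absorbing \cite{LP,KP} uses pure infiniteness and $K$-theory. Its known dynamical versions need a supply of approximately invariant proper isometries. In our situation there may be none, as the fixed-point algebra of the sequence algebra can have a character. We use a different argument. Rotating one Hilbert space of isometries towards an orthogonal one defines a derivation, and we write down approximately invariant elements that implement this derivation up to an error of order $n^{-1/2}$. Integration yields a uniqueness theorem; see Lemma \ref{rotation}. Such rotations are familiar from Pimsner's work \cite{Pi}, and the linear cut-off that we employ is in the tradition of Berg's technique. Central embeddings come from a variant of Popescu's Poisson kernel \cite{Po}. For the trivial group, this amounts to a short and elementary proof of $\CO_\infty\cong\CO_\infty\otimes\CO_\infty$. As nuclearity plays no role, the method also applies to Toeplitz--Pimsner algebras over arbitrary coefficient algebras; see Theorem \ref{pimsner}.

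\section{Preliminaries}

\begin{nota}
The following conventions are in force throughout.
\begin{itemize}[leftmargin=*]
\item $G$ is a second-countable, locally compact group, and actions are point-norm continuous. We write $a=_\eps b$ for $\|a-b\|\leq\eps$.
\item The symbols $\cc$ and $\scc$ denote cocycle conjugacy and strong cocycle conjugacy. The latter requires the cocycle to be an approximate coboundary; see \cite[1.2]{Sz2}. An action $\alpha$ \emph{absorbs} $\gamma$ if $\alpha\cc\alpha\otimes\gamma$. It is \emph{equivariantly $\CD$-stable} if it absorbs the trivial action on $\CD$.
\item Let $\beta: G\curvearrowright B$ be an action on a unital \cstar-algebra, $\eps>0$ and $K\subset G$ compact. Then $\CU_0(B^\beta_{\eps,K})$ is the set of unitaries joined to $\eins$ by a continuous path of unitaries $u$ satisfying $\max_{g\in K}\|\beta_g(u)-u\|\leq\eps$.
\item A \emph{representation} $\rho$ of $G$ is a strongly continuous unitary representation on a non-zero, separable Hilbert space $\CH_\rho$. Inner products are linear in the second variable. We write $\rho^\infty=\rho\otimes\id_{\ell^2}$, and $(e_j)_j$ for the standard basis of $\ell^2$. The trivial and left-regular representations are $1_G$ and $\lambda$.
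\item We write $\tau\prec\rho$ for weak containment; see \cite[Appendix F]{BHV}. It is compatible with direct sums and tensor products.
\item The Fock representation and its positive part are
\[
\CF(\rho)=1_G\oplus\CF_+(\rho),\qquad \CF_+(\rho)=\bigoplus_{n\geq1}\rho^{\otimes n}.
\]
The summand $1_G$ is spanned by the vacuum vector $\Omega$.
\end{itemize}
\end{nota}

\begin{rem}\label{sequences}
For an action $\beta: G\curvearrowright B$, let $B_{\infty,\beta}$ be the subalgebra of $B_\infty=\ell^\infty(\mathbb{N},B)/c_0(\mathbb{N},B)$ on which the induced action is continuous. Likewise, $F_{\infty,\beta}(B)$ is the continuous part of $(B_\infty\cap B')/\operatorname{Ann}(B,B_\infty)$. It equals $B_{\infty,\beta}\cap B'$ if $B$ is unital. We denote all induced actions by $\beta$ again.

If a bounded sequence $(x_n)_n$ represents an element of $B_{\infty,\beta}$, then the maps $g\mapsto\beta_g(x_n)$ are equicontinuous; see \cite[1.11]{Sz2}. Hence estimates in $B_{\infty,\beta}$ pass to representatives uniformly over compact subsets of $G$. Moreover, for unital $B$, every element of $\CU_0\big((B_{\infty,\beta})^\beta_{\eps,K}\big)$ is represented by a sequence in $\CU_0(B^\beta_{2\eps,K})$; see \cite[1.16]{Sz2}.
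\end{rem}

An action $\gamma$ on a unital \cstar-algebra $\CD$ has \emph{approximately $G$-inner half-flip} if there are unitaries $u_n\in\CD\otimes\CD$ such that $u_n(x\otimes\eins)u_n^*\to\eins\otimes x$ for all $x\in\CD$, and $(\gamma\otimes\gamma)_g(u_n)-u_n\to0$ uniformly on compact sets. The first part of the next theorem may be taken as a definition.

\begin{theorem}[see {\cite[4.6, 4.7]{Sz1} and \cite[1.6, 4.9]{Sz2}}]\label{szabo}
Let $\gamma: G\curvearrowright\CD$ be an action on a separable, unital \cstar-algebra $\CD\neq\IC$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $\gamma$ is semi-strongly self-absorbing if and only if it has approximately $G$-inner half-flip and there is a unital, equivariant $*$-homomorphism $\CD\to\CD_{\infty,\gamma}\cap\CD'$.
\end{enumerate}
Assume that this is the case.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*,start=2]
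\item An action $\alpha$ on a separable \cstar-algebra $A$ absorbs $\gamma$ if and only if $\alpha\scc\alpha\otimes\gamma$, if and only if there is a unital, equivariant $*$-homomorphism $\CD\to F_{\infty,\alpha}(A)$.
\item Suppose that there is a unital, equivariant $*$-homomorphism from $\CD$ to the sequence algebra of
\[
\CD^{(2)}=\{f\in C([0,1],\CD\otimes\CD)\mid f(0)\in\CD\otimes\eins,\ f(1)\in\eins\otimes\CD\}.
\]
Then $\gamma$ is unitarily regular. Equivalently, the separable $\gamma$-absorbing systems are closed under equivariant extensions.
\end{enumerate}
\end{theorem}

\begin{lemma}[see {\cite[1.4]{Kas}}]\label{kasparov}
Let $\beta: G\curvearrowright J$ be an action on a separable \cstar-algebra, and let $X$ be a separable set of multipliers of $J$. Then $J$ has an approximate unit of positive contractions $k_m$ such that $[k_m,x]\to0$ for $x\in X$, and $\beta_g(k_m)-k_m\to0$ uniformly on compact sets.
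\end{lemma}

Until Section \ref{sec:coefficients}, we apply this only to $J=\CK(\CH_\rho)$. It then provides compact positive contractions $k_m\to\eins$ in the strong topology with $\|\rho_gk_m\rho_g^*-k_m\|\to0$ uniformly on compact sets. No amenability is required.

\begin{lemma}\label{voiculescu}
Let $\sigma$ and $\rho$ be representations such that $\sigma(f)=0$ whenever $f\in\mathrm{C}^*(G)$ and $\rho(f)$ is compact. Then there are isometries $V_n:\CH_\sigma\to\CH_\rho$ that converge weakly to zero and satisfy
\[
\max_{g\in K}\|\rho_gV_n\xi-V_n\sigma_g\xi\|\to0
\]
for all $\xi\in\CH_\sigma$ and compact $K\subset G$. In particular, such isometries $\CH_\sigma\to\CH_{\tau^\infty}$ exist whenever $\sigma\prec\tau$.
\end{lemma}
\begin{proof}
Voiculescu's theorem \cite{Vo} yields isometries $W_n:\CH_\sigma\otimes\ell^2\to\CH_\rho$ with $\|\rho(f)W_n-W_n\sigma^\infty(f)\|\to0$ for all $f\in\mathrm{C}^*(G)$. Put $V_n=W_n(\,\cdot\otimes e_{j(n)})$, where $j(n)$ grows so fast that $V_n\to0$ weakly. The translates of any $f$ by elements of $K$ form a compact subset of $\mathrm{C}^*(G)$. This gives the estimate for vectors $\xi=\sigma(f)\eta$, which are dense.
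\end{proof}

\begin{defi}
Let $\beta: G\curvearrowright B$ be an action on a unital \cstar-algebra and $\rho$ a representation. A \emph{$\rho$-frame} in $B$ is a linear map $S:\CH_\rho\to B$ with
\[
S(\xi)^*S(\eta)=\langle\xi,\eta\rangle\eins,\qquad \beta_g(S(\xi))=S(\rho_g\xi).
\]
Two frames $S$ and $T$ are \emph{orthogonal}, written $S\perp T$, if $S(\xi)^*T(\eta)=0$ for all $\xi$ and $\eta$.

If $\CH_\rho$ is infinite-dimensional, then the universal \cstar-algebra generated by a $\rho$-frame $s$ is $\CO_\infty$. The resulting action $\gamma^\rho$ is the \emph{quasi-free action} of $\rho$; see \cite{Ev}. So $\rho$-frames in $B$ correspond to unital, equivariant $*$-homomorphisms $(\CO_\infty,\gamma^\rho)\to(B,\beta)$. The algebra $\CO_\infty$ acts on the Fock space via $s(\xi)\zeta=\xi\otimes\zeta$, and one has $\gamma^\rho_g(x)\Omega=\CF(\rho)_g\,x\Omega$.
\end{defi}

Note that a family of mutually orthogonal frames is the same as a frame for the direct sum. If $S$ is a $\rho$-frame and $T$ is a $\tau$-frame, then $\xi\otimes\eta\mapsto S(\xi)T(\eta)$ is a $(\rho\otimes\tau)$-frame.

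\begin{nota}\label{theta}
Let $S$ and $T$ be $\rho$-frames in $B$. Define a bilinear map $\Theta_{T,S}:\CK(\CH_\rho)\times B\to B$ by
\[
\Theta_{T,S}\big(|\xi\rangle\langle\eta|,x\big)=T(\xi)\,x\,S(\eta)^*.
\]
The singular value decomposition of a finite-rank operator $k$ shows that $\|\Theta_{T,S}(k,x)\|\leq\|k\|\|x\|$, so this is well-defined. The following identities are immediate for rank-one operators, and will be used without further mention:
\begin{align*}
\Theta_{T,S}(k,x)^*&=\Theta_{S,T}(k^*,x^*),\\
\Theta_{T,S}(k,x)S(\xi)&=T(k\xi)x,\\
\Theta_{R,T}(k,x)\Theta_{T,S}(l,y)&=\Theta_{R,S}(kl,xy),\\
\beta_g(\Theta_{T,S}(k,x))&=\Theta_{T,S}(\rho_gk\rho_g^*,\beta_g(x)).
\end{align*}
Moreover, $\Theta_{T,S}(k,x)R(\xi)=0$ for every frame $R\perp S$.
\end{nota}

We will need the following diagonal argument.

\begin{lemma}\label{diagonal}
Let $\beta: G\curvearrowright B$ be an action on a unital \cstar-algebra and $X,Y\subset B_{\infty,\beta}$ separable subsets. Let $R_m:\CH_\rho\to B_{\infty,\beta}$ be linear maps with $R_m(\xi)^*R_m(\eta)=\langle\xi,\eta\rangle\eins$. Suppose that
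\[
\max_{g\in K}\|\beta_g(R_m(\xi))-R_m(\rho_g\xi)\|\to0,\quad xR_m(\xi)\to0,\quad [y,R_m(\xi)]\to0
\]
for all $\xi\in\CH_\rho$, compact $K\subset G$, $x\in X$ and $y\in Y$. Then there is a $\rho$-frame $R$ in $B_{\infty,\beta}$ with $xR(\xi)=0=[y,R(\xi)]$ for all such $\xi,x,y$.
\end{lemma}
\begin{proof}
Fix an orthonormal basis $(\xi_i)_i$ and put $\rho_{ji}(g)=\langle\xi_j,\rho_g\xi_i\rangle$. Fix dense sequences $x_j\in X$ and $y_j\in Y$, and an exhaustion $K_m\nearrow G$ by compact sets. Choose representing sequences for $x_j$, $y_j$ and $R_m(\xi_i)$, the last consisting of contractions $(r_{m,i,n})_n$. For $i,j,l\leq m$ and $g\in K_m$, consider the expressions
\begin{gather*}
R_m(\xi_i)^*R_m(\xi_j)-\delta_{ij}\eins,\qquad x_jR_m(\xi_i),\qquad [y_j,R_m(\xi_i)],\\
\beta_g(R_m(\xi_i))-\textstyle\sum_{p\leq l}\rho_{pi}(g)R_m(\xi_p).
\end{gather*}
By \ref{sequences}, there are $n_1<n_2<\dots$ such that, at every index $n\geq n_m$, their norms exceed those in $B_{\infty,\beta}$ by at most $1/m$. Let $R(\xi_i)\in B_\infty$ be represented by $r_{m,i,n}$ for $n_m\leq n<n_{m+1}$. These are isometries with orthogonal ranges, so $R$ extends to a linear map with the required algebraic relations. For all $g$, $i$ and $l$, we obtain
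\[
\|\beta_g(R(\xi_i))-R(\rho_g\xi_i)\|\leq2\Big(\sum_{p>l}|\rho_{pi}(g)|^2\Big)^{1/2}.
\]
So $R$ is equivariant, and hence takes values in $B_{\infty,\beta}$.
\end{proof}

\section{Uniqueness for orthogonal frames}

\noindent
This section contains three constructions with orthogonal frames. The first is the main technical point of the paper.

\begin{lemma}\label{rotation}
Let $\beta: G\curvearrowright B$ be an action on a unital \cstar-algebra and let $S\perp T$ be two $\rho$-frames in $B$. Let $\eps>0$, let $K\subset G$ be compact, and let $\Xi\subset\CH_\rho$ be a finite set of unit vectors. Then there is $u\in\CU_0(B^\beta_{\eps,K})$ with $uS(\xi)u^*=_\eps T(\xi)$ for all $\xi\in\Xi$.
\end{lemma}
\begin{proof}
Choose $n$ with $2/\sqrt n\leq\eps/4$. Then choose $\delta>0$ with $(1+2\sqrt n)\delta\leq\eps/4$ and $2n^2\delta\leq\eps/2$. By \ref{kasparov}, there is a positive contraction $k\in\CK(\CH_\rho)$ with $k\xi=_\delta\xi$ for $\xi\in\Xi$ and $\rho_gk\rho_g^*=_\delta k$ for $g\in K$. Define contractions
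\[
z_0=\Theta_{T,S}(k,\eins),\qquad z_{j+1}=\Theta_{S,S}(k,z_j).
\]
As $S\perp T$, we have $z_0^*z_{j+1}=0$. We also have $z_{i+1}^*z_{j+1}=\Theta_{S,S}(k^2,z_i^*z_j)$. Hence
\begin{equation}\label{rot:e1}
z_i^*z_j=0\quad\text{for}~i\neq j.
\end{equation}
Furthermore,
\begin{equation}\label{rot:e2}
\begin{aligned}
z_0S(\xi)&=T(k\xi), &\qquad z_{j+1}S(\xi)&=S(k\xi)z_j,\\
z_0^*S(\xi)&=0, & z_{j+1}^*S(\xi)&=S(k\xi)z_j^*.
\end{aligned}
\end{equation}
Consider the skew-adjoint elements
\begin{equation}\label{rot:e3}
x=\sum_{j=0}^{n-1}\Big(1-\frac jn\Big)(z_j-z_j^*),\qquad w=\frac1n\sum_{j=0}^{n-1}(z_j-z_j^*).
\end{equation}
By \eqref{rot:e1}, we have $\|x\|\leq2\sqrt n$ and $\|w\|\leq2/\sqrt n$. By \eqref{rot:e2}, we have $xS(\xi)=T(k\xi)+S(k\xi)(x-w)$. Therefore
\[
[x,S(\xi)]-T(\xi)=T(k\xi-\xi)+S(k\xi-\xi)x-S(k\xi)w,
\]
and so
\begin{equation}\label{rot:e4}
\|[x,S(\xi)]-T(\xi)\|\leq\eps/2\quad\text{for}~\xi\in\Xi.
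\end{equation}
For $g\in K$, induction gives $\|\beta_g(z_j)-z_j\|\leq(j+1)\delta$. Thus
\begin{equation}\label{rot:e5}
\|\beta_g(x)-x\|\leq2n^2\delta\leq\eps/2\quad\text{for}~g\in K.
\end{equation}

For $0\leq t\leq\pi/2$, consider the orthogonal $\rho$-frames
\[
S_t=\cos(t)S+\sin(t)T,\qquad T_t=-\sin(t)S+\cos(t)T,
\]
and note that $\frac{d}{dt}S_t(\xi)=T_t(\xi)$. Apply the above construction to $(S_t,T_t)$ with the same $n$ and $k$. This yields a norm-continuous path of skew-adjoint elements $x_t$ satisfying \eqref{rot:e4} for $(S_t,T_t)$, as well as \eqref{rot:e5}. Let $u_t$ be the unitary path with $u_0=\eins$ and $\frac{d}{dt}u_t=x_tu_t$. Then
\begin{align*}
\tfrac{d}{dt}\big(u_t^*S_t(\xi)u_t\big)&=u_t^*\big(T_t(\xi)-[x_t,S_t(\xi)]\big)u_t,\\
\tfrac{d}{dt}\big(u_t^*\beta_g(u_t)\big)&=u_t^*\big(\beta_g(x_t)-x_t\big)\beta_g(u_t).
\end{align*}
For $\xi\in\Xi$ and $g\in K$, both derivatives have norm at most $\eps/2$. Since $\pi/2<2$, the unitary $u=u_{\pi/2}$ is as desired.
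\end{proof}

The second construction turns an orthogonal frame into a commuting one.

\begin{lemma}\label{central}
Let $\beta: G\curvearrowright B$ be an action on a unital \cstar-algebra. Let $S$ be a $\rho$-frame and $T$ a $\tau$-frame in $B_{\infty,\beta}$ with $S\perp T$. Then there is a $\tau$-frame in $B_{\infty,\beta}$ that commutes with the \cstar-algebra generated by $S$.
\end{lemma}
\begin{proof}
Let $k\in\CK(\CH_\rho)$ be positive with $\|k\|\leq a<1$. Put
\[
\Lambda=\Theta_{S,S}(k,\,\cdot\,),\qquad b=\big(\eins-\Theta_{S,S}(k^2,\eins)\big)^{1/2},\qquad R(\eta)=\sum_{j=0}^\infty\Lambda^j\big(T(\eta)b\big).
\]
The series converges because $\|\Lambda\|\leq a$, and we have
\begin{equation}\label{cen:e1}
R(\eta)=\Theta_{S,S}(k,R(\eta))+T(\eta)b.
\end{equation}
Let $q=R(\eta)^*R(\eta')-\langle\eta,\eta'\rangle\eins$. From \eqref{cen:e1} and $S\perp T$, we get $q=\Theta_{S,S}(k^2,q)$. So $\|q\|\leq a^2\|q\|$, which forces $q=0$.

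Since $bS(\xi)=S((\eins-k^2)^{1/2}\xi)$, equation \eqref{cen:e1} also yields
\begin{equation}\label{cen:e2}
\begin{aligned}
R(\eta)S(\xi)&=S(k\xi)R(\eta)+T(\eta)S\big((\eins-k^2)^{1/2}\xi\big),\\
S(\xi)^*R(\eta)&=R(\eta)S(k\xi)^*.
\end{aligned}
\end{equation}

Let $g\in G$ and $\delta=\|\rho_gk\rho_g^*-k\|$. Then $\|\beta_g(b^2)-b^2\|\leq2\delta$, and hence $\|\beta_g(b)-b\|\leq\sqrt{2\delta}$. The element $d=\beta_g(R(\eta))-R(\tau_g\eta)$ satisfies
\[
d=\Theta_{S,S}\big(\rho_gk\rho_g^*-k,\beta_g(R(\eta))\big)+\Lambda(d)+T(\tau_g\eta)(\beta_g(b)-b).
\]
It follows that
\begin{equation}\label{cen:e3}
\|d\|\leq(1-a)^{-1}\big(\delta+\sqrt{2\delta}\big)\|\eta\|.
\end{equation}

Now let $a_m=1-1/m$. Multiply a subsequence of the approximate unit from \ref{kasparov} by $a_m$. This gives operators $k_m\to\eins$ in the strong topology with $\|k_m\|\leq a_m$. For a sufficiently sparse subsequence, the bound in \eqref{cen:e3} tends to zero uniformly on compact sets. By \eqref{cen:e2}, the associated maps $R_m$ asymptotically commute with all $S(\xi)$ and $S(\xi)^*$. The claim follows from \ref{diagonal}.
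\end{proof}

The third construction goes in the opposite direction.

\begin{lemma}\label{orthogonal}
Let $\beta: G\curvearrowright B$ be an action on a unital \cstar-algebra. Let $S,S',S''$ be mutually orthogonal $\rho$-frames in $B_{\infty,\beta}$, and let $T\perp T'$ be two further $\rho$-frames. Suppose that $S'$ and $S''$ commute with the \cstar-algebra generated by $T$. Then there is a $\rho$-frame in $B_{\infty,\beta}$ that is orthogonal to both $S$ and $T$.
\end{lemma}
\begin{proof}
Take $k_m\in\CK(\CH_\rho)$ as in \ref{kasparov}. Put $z_m=\Theta_{T',T}(k_m,\eins)$ and
\[
R_m(\xi)=S'(\xi)(\eins-z_m^*z_m)^{1/2}+S''(\xi)z_m.
\]
Then $R_m(\xi)^*R_m(\eta)=\langle\xi,\eta\rangle\eins$ and $S(\eta)^*R_m(\xi)=0$. The elements $z_m$ are asymptotically invariant, uniformly on compact sets, so the maps $R_m$ are asymptotically equivariant in the same sense. Finally, $T(\eta)^*z_m=0$ and $z_m^*z_m=\Theta_{T,T}(k_m^2,\eins)$. Hence
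\[
T(\eta)^*R_m(\xi)=S'(\xi)\,T\big((\eins-k_m^2)^{1/2}\eta\big)^*\to0.
\]
The claim follows from \ref{diagonal}.
\end{proof}

\section{Classification of quasi-free actions}

\begin{defi}\label{ample}
A representation $\rho$ is called \emph{ample} if there is a representation $\sigma$ such that
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item $\sigma(f)=0$ whenever $f\in\mathrm{C}^*(G)$ and $\rho(f)$ is compact;
\item $\rho\prec\sigma\otimes\CF(\rho)$.
\end{enumerate}
\end{defi}

Condition (a) forces $\CH_\rho$ to be infinite-dimensional. If $\rho(\mathrm{C}^*(G))$ contains no non-zero compact operators, then $\rho$ is ample with $\sigma=\rho$. In particular, $\tau^\infty$ is ample for every representation $\tau$.

\begin{prop}\label{existence}
Let $\rho$ be ample, and write $(\CD,\gamma)=(\CO_\infty,\gamma^\rho)$ with its generating frame $s$. Let $\tau\prec\CF_+(\rho)$. Then $\CD_{\infty,\gamma}$ contains a $\tau$-frame orthogonal to $s$, and $\CD_{\infty,\gamma}\cap\CD'$ contains a $\tau$-frame.
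\end{prop}
\begin{proof}
Let $\sigma$ be as in \ref{ample}. Apply \ref{voiculescu} to obtain isometries $V_n:\CH_{\sigma^\infty}\to\CH_\rho$. The sequences $(s(V_n\eta))_n$ define a $\sigma^\infty$-frame in $\CD_{\infty,\gamma}$. It is orthogonal to $s$ because $V_n\to0$ weakly. Split it into mutually orthogonal $\sigma$-frames $S_{m,j}$ for $m\geq0$ and $j\geq1$. The frames
\[
\eta\otimes\xi_1\otimes\dots\otimes\xi_m\longmapsto S_{m,j}(\eta)s(\xi_1)\cdots s(\xi_m)
\]
are mutually orthogonal, so they combine to a $(\sigma\otimes\CF(\rho))^\infty$-frame $L\perp s$. Next, we have
\[
\tau\prec\rho\otimes\CF(\rho)\prec\sigma\otimes\CF(\rho)\otimes\CF(\rho)\prec\sigma\otimes\CF(\rho).
\]
Compose $L$ with the isometries that \ref{voiculescu} provides for this weak containment, and apply \ref{diagonal}. This yields a $\tau$-frame orthogonal to $s$. The second claim now follows from \ref{central}.
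\end{proof}

\begin{theorem}\label{ssa}
Let $G$ be a second-countable, locally compact group and $\rho$ an ample representation. Then $\gamma^\rho$ is semi-strongly self-absorbing and unitarily regular. An action $\alpha$ on a separable \cstar-algebra $A$ satisfies $\alpha\scc\alpha\otimes\gamma^\rho$ if and only if $F_{\infty,\alpha}(A)$ contains a $\rho$-frame.
\end{theorem}
\begin{proof}
Keep the notation of \ref{existence}. Taking $\tau=\rho$ there, we get a unital, equivariant $*$-homomorphism $\CD\to\CD_{\infty,\gamma}\cap\CD'$. Taking $\tau=\rho\oplus\rho$, we get $\rho$-frames $s',s''$ in $\CD_{\infty,\gamma}$ such that $s,s',s''$ are mutually orthogonal.

Let $(B,\beta)=(\CD\otimes\CD,\gamma\otimes\gamma)$. Apply \ref{orthogonal} to the frames
\[
S=s\otimes\eins,\quad S'=s'\otimes\eins,\quad S''=s''\otimes\eins,\quad T=\eins\otimes s,\quad T'=\eins\otimes s'
\]
in $B_{\infty,\beta}$. We obtain a $\rho$-frame $R$ orthogonal to both $S$ and $T$. Given $\eps$, $K$ and $\Xi$, apply \ref{rotation} inside $B_{\infty,\beta}$ to the pairs $(S,R)$ and $(R,T)$. The product of the two unitaries lies in $\CU_0\big((B_{\infty,\beta})^\beta_{2\eps,K}\big)$, and conjugates $s(\xi)\otimes\eins$ to within $2\eps$ of $\eins\otimes s(\xi)$ for $\xi\in\Xi$.

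Passing to representatives by \ref{sequences}, we find unitary paths $u_m:[0,1]\to B$ with $u_m(0)=\eins$ such that
\[
\max_{0\leq t\leq 1}\,\max_{g\in K}\|\beta_g(u_m(t))-u_m(t)\|\to0
\]
for all compact $K\subset G$, and
\[
d_m(x):=\eins\otimes x-u_m(1)(x\otimes\eins)u_m(1)^*\to0
\]
for all $x\in\CD$. So $\gamma$ has approximately $G$-inner half-flip. Moreover, the maps
\[
\psi_m:\CD\to\CD^{(2)},\qquad\psi_m(x)(t)=u_m(t)(x\otimes\eins)u_m(t)^*+t\,d_m(x)
\]
induce a unital, equivariant $*$-homomorphism into the sequence algebra of $\CD^{(2)}$. All claims now follow from \ref{szabo}.
\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{classification}
Let $G$ be a second-countable, locally compact group, and let $\rho$ and $\tau$ be ample representations.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $\gamma^\rho$ absorbs $\gamma^\tau$ if and only if $\tau\prec\CF_+(\rho)$.
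\item One has $\gamma^\rho\cc\gamma^\tau$ if and only if $\gamma^\rho\scc\gamma^\tau$, if and only if $\CF_+(\rho)$ and $\CF_+(\tau)$ are weakly equivalent.
\item The weak equivalence classes occurring in \textup{(ii)} are exactly those of the representations $\nu$ with $\nu\otimes\nu\prec\nu$.
\end{enumerate}
\end{theorem}
\begin{proof}
(i): The ``if'' part follows from \ref{existence} and \ref{ssa}. In particular, $\gamma^\tau$ absorbs $\gamma^{\tau^\infty}$. So if $\gamma=\gamma^\rho$ absorbs $\gamma^\tau$, then $(\CO_\infty)_{\infty,\gamma}$ contains a $\tau^\infty$-frame $R$.

Fix a unit vector $\xi\in\CH_\tau$ and $m\geq1$. For $j\leq m$, let $(r_{j,n})_n$ represent $R(\xi\otimes e_j)$, and put $\zeta_{j,n}=r_{j,n}\Omega\in\CH_{\CF(\rho)}$. By \ref{sequences}, we have
\[
\langle\zeta_{j,n},\CF(\rho)_g\zeta_{j,n}\rangle=\langle\Omega,r_{j,n}^*\gamma_g(r_{j,n})\Omega\rangle\stackrel{n\to\infty}{\longrightarrow}\langle\xi,\tau_g\xi\rangle
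\]
uniformly on compact sets. The vectors $\zeta_{1,n},\dots,\zeta_{m,n}$ are asymptotically orthonormal. So for each large $n$, some $j$ satisfies $|\langle\Omega,\zeta_{j,n}\rangle|^2\leq2/m$. Removing the vacuum component of this vector changes its coefficient function by at most $2/m$. As $m$ and $\xi$ were arbitrary, we conclude that $\tau\prec\CF_+(\rho)$.

(ii): Both actions absorb themselves. Hence, if they are cocycle conjugate, then they absorb each other. Conversely, if they absorb each other, then $\gamma^\rho\scc\gamma^\rho\otimes\gamma^\tau\scc\gamma^\tau$ by \ref{szabo}(ii). Since $\CF_+(\rho)\otimes\CF_+(\rho)\prec\CF_+(\rho)$, the condition $\tau\prec\CF_+(\rho)$ is equivalent to $\CF_+(\tau)\prec\CF_+(\rho)$. Now apply (i).

(iii): We have just noted that the condition is necessary. If $\nu\otimes\nu\prec\nu$, then $\CF_+(\nu^\infty)$ is weakly equivalent to $\nu$.
\end{proof}

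\begin{nota}
We write $\gamma^G=\gamma^{\lambda^\infty}$. By Fell's absorption principle, its invariant is $\CF_+(\lambda^\infty)\cong\lambda^\infty$.
\end{nota}

\begin{cor}\label{tempered}
Let $G$ be a countable group and $\rho$ a faithful, infinite-di\-men\-sion\-al representation with $\rho\prec\lambda$. Then $\gamma^\rho\scc\gamma^G$.
\end{cor}
\begin{proof}
For an orthonormal basis $(\xi_i)_{i\geq1}$, let $\varphi(g)=\sum_i2^{-i}\langle\xi_i,\rho_g\xi_i\rangle$. Then $|\varphi|\leq1$, and $\varphi(g)=1$ only at the neutral element. So $\frac1N\sum_{n=1}^N\varphi^n$ converges pointwise to the indicator function of the neutral element. This shows $\lambda\prec\CF_+(\rho)$. The reverse containment follows from $\rho\prec\lambda$ and Fell's principle.

The image of $\mathrm{C}^*(G)$ in the Calkin algebra of $\CH_\rho$ is unital and non-zero. Let $\sigma$ be any unital representation of it on a separable Hilbert space. Then $\rho\prec\lambda\prec\sigma\otimes\lambda\prec\sigma\otimes\CF(\rho)$. So $\rho$ is ample, and \ref{classification} applies.
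\end{proof}

\section{Equivariant $\CO_\infty$-absorption}

\noindent
Gabe--Szab\'o \cite{GS} call an action $\alpha: G\curvearrowright A$ \emph{isometrically shift-absorbing} if $F_{\infty,\alpha}(A)$ contains a $\lambda$-frame. This turns out to be a tensorial absorption property for every group.

\begin{cor}\label{shift}
Let $G$ be a non-trivial, second-countable, locally compact group. An action $\alpha$ on a separable \cstar-algebra is isometrically shift-absorbing if and only if $\alpha\scc\alpha\otimes\gamma^G$. This property passes to equivariant extensions.
\end{cor}
\begin{proof}
By \ref{ssa}, it suffices to produce a $\lambda^\infty$-frame from a $\lambda$-frame. Taking products gives a $(\lambda\otimes\lambda)$-frame, and hence two orthogonal $\lambda$-frames $S_1,S_2$ by Fell's principle. For $n\geq0$, the products $S_1(\xi_1)\cdots S_1(\xi_n)S_2(\eta)$ define mutually orthogonal $\lambda^{\otimes(n+1)}$-frames. Each of them restricts to a $\lambda$-frame.
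\end{proof}

The next lemma is essentially known, and is proved for outer actions in \cite[Section 3]{GS}. The argument goes back to Nakamura \cite{Na} and Izumi--Matui \cite{IM}. We include it in order to cover arbitrary actions. An automorphism is called inner if it is implemented by a unitary multiplier.

\begin{lemma}\label{outer-frames}
Let $G$ be a countable group and $\alpha: G\curvearrowright A$ an action on a Kirchberg algebra. Let $N$ be the normal subgroup of all $g$ for which $\alpha_g$ is inner. Then $F_{\infty,\alpha}(A)$ contains a frame for the representation of $G$ on $\ell^2(G/N)\otimes\ell^2$.
\end{lemma}
\begin{proof}
Let $\omega$ be a free ultrafilter and $F=(A_\omega\cap A')/\operatorname{Ann}(A,A_\omega)$. This \cstar-algebra is unital, simple and purely infinite; see \cite[2.12]{Kir}.

We first check that $\alpha_g$ is outer on $F$ for $g\notin N$. By \cite[2.1]{Kis}, there is an irreducible representation $\phi$ of $A$ that is not equivalent to $\phi\circ\alpha_g$. So $\eins\oplus0$ is a central element of $(\phi\oplus\phi\circ\alpha_g)(A)''$. Kaplansky's theorem and the convexity argument of \cite{AP} give a bounded central sequence $x_n\in A$ with $\phi(x_n)\to\eins$ and $\phi(\alpha_g(x_n))\to0$ strongly. Every subsequence defines an element of $F$ not fixed by $\alpha_g$. On the other hand, any given unitary in $F$ commutes with the element defined by a suitable subsequence. So no unitary in $F$ implements $\alpha_g$.

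Let $M\subset G\setminus N$ be finite and $0<\eps<1$. By Kishimoto's lemma for outer automorphisms of simple \cstar-algebras \cite[3.2]{Kis}, there is a positive element $x\in F$ of norm one with $\|x\alpha_g(x)\|\leq\eps$ for $g\in M$. By pure infiniteness, there are isometries $t_1,t_2,\dots\in F$ with orthogonal ranges and $xt_j=_\eps t_j$. Then $\|t_i^*\alpha_g(t_j)\|\leq3\eps$ for all $i,j$ and $g\in M$.

A diagonal argument now yields isometries $t_j\in F_{\infty,\alpha}(A)$ with orthogonal ranges such that $t_i^*\alpha_g(t_j)=0$ for all $g\notin N$. Inner automorphisms act trivially on $F_{\infty,\alpha}(A)$. Hence $\delta_{gN}\otimes e_j\mapsto\alpha_g(t_j)$ defines the desired frame.
\end{proof}

\begin{theorem}\label{absorption}
Let $G$ be a countable group and $\alpha: G\curvearrowright A$ an action on a Kirchberg algebra. Let $N$ be the subgroup acting by inner automorphisms, and view $\gamma^{G/N}$ as a $G$-action. Then
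\[
(A,\alpha)\scc(A\otimes\CO_\infty,\alpha\otimes\gamma^{G/N}).
\]
Moreover, $\alpha$ is pointwise outer if and only if it absorbs $\gamma^G$. Up to cocycle conjugacy, $\gamma^G$ is the only pointwise outer action on a Kirchberg algebra that is absorbed by all such actions.
\end{theorem}
\begin{proof}
The first claim follows from \ref{outer-frames} and \ref{ssa}. If $\alpha$ absorbs $\gamma^G$, then $F_{\infty,\alpha}(A)$ contains a $\lambda$-frame. So $G$ acts faithfully on this algebra, and $\alpha$ is pointwise outer. This applies in particular to $\gamma^G$ itself. If $\gamma$ is another action with the last stated property, then $\gamma\cc\gamma\otimes\gamma^G\cc\gamma^G$.
\end{proof}

\section{Equivariant $\CZ$-stability}

\begin{theorem}\label{gap}
Let $G$ be a second-countable, locally compact group and $\rho$ an ample representation. The following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
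\item $1_G\prec\CF_+(\rho)$.
\item $\gamma^\rho$ is equivariantly $\CO_\infty$-stable.
\item $\gamma^\rho$ is equivariantly $\CZ$-stable.
\item The fixed-point algebra of $(\CO_\infty)_{\infty,\gamma^\rho}$ has no characters.
\end{enumerate}
\end{theorem}
\begin{proof}
(i)$\implies$(ii): Apply \ref{classification}(i) to $\tau=1_G^\infty$, for which $\gamma^\tau$ is trivial.

(ii)$\implies$(iii): This follows from $\CO_\infty\cong\CO_\infty\otimes\CZ$.

(iii)$\implies$(iv): By \ref{szabo}(ii), the fixed-point algebra contains $\CZ$ unitally.

(iv)$\implies$(i): Suppose that (i) fails. Then there are a compact set $K\subset G$ and $c>0$ such that $\max_{g\in K}\|\CF(\rho)_g\zeta-\zeta\|\geq c\|\zeta\|$ for all $\zeta\perp\Omega$. For every $x\in\CO_\infty$, this gives
\[
\|x\Omega-\langle\Omega,x\Omega\rangle\Omega\|\leq c^{-1}\max_{g\in K}\|\gamma^\rho_g(x)-x\|.
\]
If $(x_n)_n$ represents a fixed point, then the right-hand side tends to zero along it by \ref{sequences}. So for a free ultrafilter $\omega$, the state $(x_n)_n\mapsto\lim_{n\to\omega}\langle\Omega,x_n\Omega\rangle$ is multiplicative on the fixed-point algebra.
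\end{proof}

\begin{cor}\label{winter}
A second-countable, locally compact group $G$ is amenable if and only if $\gamma^G$ is equivariantly $\CZ$-stable. A countable group is amenable if and only if all its semi-strongly self-absorbing actions are equivariantly $\CZ$-stable.
\end{cor}
\begin{proof}
By Hulanicki's theorem, $G$ is amenable if and only if $1_G\prec\lambda$. So the first claim follows from \ref{gap}. Together with \ref{ssa}, this also gives the ``if'' part of the second claim.

The ``only if'' part is known. The underlying \cstar-algebra of a semi-strongly self-absorbing action is strongly self-absorbing. It is therefore simple, nuclear and $\CZ$-stable, and it is either purely infinite or has a unique trace \cite{TW,Wi}. All actions of countable amenable groups on such algebras are equivariantly $\CZ$-stable by \cite{Sz3,Sz4}; see also \cite{Ga}.
\end{proof}

\begin{example}
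Let $G$ be abelian. Weak equivalence classes of representations correspond to their supports in $\widehat G$. So by \ref{classification}, the quasi-free actions of ample representations are classified by the non-empty closed subsemigroups of $\widehat G$. Such an action is equivariantly $\CZ$-stable exactly when the semigroup contains the neutral element. For $G=\IR$, the semigroups $[a,\infty)$ with $a>0$ give a continuum of pairwise non-cocycle-conjugate, semi-strongly self-absorbing flows on $\CO_\infty$, none of which is equivariantly $\CZ$-stable.
\end{example}

\begin{example}
Let $G$ be the free group on two generators and $2\leq p<\infty$. An $\ell^p$-representation is one having a dense subspace of vectors with matrix coefficients in $\ell^p(G)$. This class is closed under direct sums and under tensoring with arbitrary representations. Choose an $\ell^p$-representation $\nu_p$ of infinite multiplicity that weakly contains all others. Then $\lambda\prec\nu_p$ and $\nu_p\otimes\nu_p\prec\nu_p$. By Okayasu's theorem \cite{Ok}, the $\nu_p$ are pairwise not weakly equivalent. In particular $1_G\not\prec\nu_p$, as otherwise $\nu_q\prec\nu_q\otimes\nu_p\prec\nu_p\prec\nu_q$ for $q>p$. So the actions $\gamma^{\nu_p}$ are pointwise outer, semi-strongly self-absorbing and pairwise not cocycle conjugate, and none of them is equivariantly $\CZ$-stable.
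\end{example}

\section{Coefficient algebras}\label{sec:coefficients}

\noindent
In this section, we show that the argument of \ref{rotation} works over an arbitrary coefficient algebra. Fix an action of $G$ on a separable, unital \cstar-algebra $C$.

\begin{nota}
By a \emph{correspondence}, we mean a countably generated Hilbert $C$-module $E$ with a unital left action of $C$ and a compatible continuous $G$-action. An $E$-frame in a $G$-\cstar-algebra containing $C$ unitally and equivariantly is an equivariant $C$-bimodule map $S$ with $S(\xi)^*S(\eta)=\langle\xi,\eta\rangle$. The Toeplitz--Pimsner algebra $\CT(E)$ is the universal $G$-\cstar-algebra generated by $C$ and an $E$-frame; see \cite{Pi}. We define $E^\infty$ and $\CF_+(E)$ as before, using interior tensor products.

We write $E'\prec E$ if there are adjointable contractions $V_n:E'\to E^\infty$ such that
\[
\langle V_n\xi,V_n\eta\rangle\to\langle\xi,\eta\rangle,\quad V_n(c\xi)-cV_n\xi\to0,\quad\max_{g\in K}\|V_n(g\xi)-gV_n\xi\|\to0
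\]
for all $\xi,\eta\in E'$, $c\in C$ and compact $K\subset G$.
\end{nota}

\begin{theorem}\label{pimsner}
Let $E$ and $E'$ be correspondences. If $E'\prec\CF_+(E)$, then $\CT(E^\infty)\scc\CT(E^\infty\oplus E')$. If also $E\prec\CF_+(E')$, then $\CT(E^\infty)\scc\CT(E'^\infty)$.
\end{theorem}
\begin{proof}
The second claim follows by comparing both sides with $\CT(E^\infty\oplus E'^\infty)$. For the first, consider the inclusion $A=\CT(E^\infty)\subset B=\CT(E^\infty\oplus E')$. Let $\beta$ be the action on $B$, and let $s\perp T$ be the generating frames for $E^\infty$ and $E'$.

As in \ref{existence}, products of generators with distinct first indices give an $\CF_+(E)^\infty$-frame $L_n$ in $A$. We may assume that all its first factors come from copies of $E$ with index at least $n$. Let $V_n$ witness $E'\prec\CF_+(E)$. The sequences $(L_n(V_n\xi))_n$ define an $E'$-frame $T'$ in $A_{\infty,\beta}$, which is orthogonal to $s$ and $T$. Consider the equivariant $*$-homomorphism $\Phi:B\to A_{\infty,\beta}$ that is the identity on $A$ and maps $T$ to $T'$. We claim that $\Phi$ is approximately implemented by approximately invariant unitaries in $B_{\infty,\beta}$.

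Let $M=E^\infty\oplus E'$. For $0\leq t\leq\pi/2$, put
\[
T_t=\cos(t)T+\sin(t)T',\qquad T_t'=-\sin(t)T+\cos(t)T'.
\]
Then $S_t(\eta\oplus\xi)=s(\eta)+T_t(\xi)$ is an $M$-frame orthogonal to $T_t'$, and $\frac{d}{dt}S_t(\eta\oplus\xi)=T_t'(\xi)$. For fixed $t$, define two frames for $M_j=M^{\otimes j}\otimes E'$ by
\begin{align*}
P_j(\mu_1\otimes\dots\otimes\mu_j\otimes\xi)&=S_t(\mu_1)\cdots S_t(\mu_j)T_t(\xi),\\
Q_j(\mu_1\otimes\dots\otimes\mu_j\otimes\xi)&=S_t(\mu_1)\cdots S_t(\mu_j)T_t'(\xi).
\end{align*}
They induce equivariant contractions
\[
\Theta_{i,j}:\CK(M_j,M_i)\to B_{\infty,\beta},\qquad |\zeta\rangle\langle\zeta'|\mapsto Q_i(\zeta)P_j(\zeta')^*.
\]
Let $\ell_\mu:M_j\to M_{j+1}$ be the creation operator for $\mu\in M$. Fix $n$ and apply \ref{kasparov} to $\CK(M_0\oplus\dots\oplus M_{n-1})$, relative to $C$, the operators $\ell_\mu$ and the coordinate projections. Compressing to the diagonal, we find positive contractions $k_j\in\CK(M_j)$ that are approximately invariant and satisfy
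\[
[k_j,c]\approx0,\qquad k_{j+1}\ell_\mu\approx\ell_\mu k_j,\qquad k_0\xi\approx\xi.
\]
Here the errors are as small as we like for finitely many $c,\mu,\xi$ and a compact subset of $G$.

Put $z_j=\Theta_{j,j}(k_j)$. These contractions are approximately invariant and approximately commute with $c$. They satisfy \eqref{rot:e1} because $S_t\perp T_t'$. For $\mu=\eta\oplus\xi$, we have $z_0S_t(\mu)=T_t'(k_0\xi)$ and $z_0^*S_t(\mu)=0$. Moreover,
\[
z_{j+1}S_t(\mu)-S_t(\mu)z_j=\Theta_{j+1,j}(k_{j+1}\ell_\mu-\ell_\mu k_j),
\]
and the same identity holds for $z_{j+1}^*$ and $z_j^*$ with $P$ and $Q$ interchanged. Define $x_t$ by the formula for $x$ in \eqref{rot:e3}. The calculation following that formula shows that $[x_t,S_t(\mu)]$ is within $2\|\mu\|/\sqrt n$ of $\frac{d}{dt}S_t(\mu)$, up to an arbitrarily small error. All estimates are uniform in $t$, and $x_t$ is continuous in $t$. Solving $\frac{d}{dt}u_t=x_tu_t$ as in \ref{rotation} proves the claim.

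Now let $\eps>0$, a compact set $K\subset G$ and finite sets $F_A\subset A$ and $F_B\subset B$ be given. Passing to representatives, we get a unitary $z\in B$ with
\[
\|[z,a]\|\leq\eps,\qquad\operatorname{dist}(z^*bz,A)\leq\eps,\qquad\|\beta_g(z)-z\|\leq\eps
\]
for all $a\in F_A$, $b\in F_B$ and $g\in K$. By the one-sided intertwining lemma \cite[2.1]{Sz1}, the existence of such unitaries implies that $A$ and $B$ are strongly cocycle conjugate.
\end{proof}

\section{Concluding remarks}

\begin{rem}
A covariant representation of $C$ on a separable Hilbert space $\CH$ gives a correspondence $\CH\otimes C$. Its Toeplitz--Pimsner algebra is the equivariant version of Kumjian's construction \cite{Ku}. The proof of \ref{voiculescu} applies verbatim to the full crossed product $C\rtimes G$. So \ref{pimsner} shows that, for representations of infinite multiplicity, the resulting action depends only on the kernel of the representation of $C\rtimes G$. Neither nuclearity nor amenability is needed. For the trivial group and amplified finite graphs, a predecessor of \ref{pimsner} is the invariance under transitive closure proved in \cite{ERS}.
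\end{rem}

\begin{rem}
Some hypothesis on $\rho$ is needed in \ref{ssa}. Let $G=\IT$ and $\rho_z(e_j)=z^je_j$ for $j\geq1$. Suppose that there were a central $\rho$-frame $R$ for $\gamma^\rho$, and let $(r_n)_n$ represent $R(e_1)$. The weight-one subspace of the Fock space is $\IC e_1$, so $|\langle e_1,r_n\Omega\rangle|\to1$. But $s(e_1)^*r_n\Omega=[s(e_1)^*,r_n]\Omega\to0$, a contradiction. Thus $\gamma^\rho$ is not semi-strongly self-absorbing. We have not classified the quasi-free actions of non-ample representations.
\end{rem}

By \ref{winter}, amenability is necessary for the equivariant version of Winter's theorem. The circle action in \cite[Section 5]{Sz2} shows that it is not sufficient beyond discrete groups. This leaves the following open.

\begin{question}
For which non-discrete, amenable, locally compact groups is every semi-strongly self-absorbing action equivariantly $\CZ$-stable?
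\end{question}

\end{document}
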